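# The central limit theorem for arbitrary linear groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Benoist and Quint proved a central limit theorem for $\log\|g_n\cdots g_1\|$ when the i.i.d. invertible matrices $g_k$ have a finite second moment and act strongly irreducibly. We remove every algebraic hypothesis. A limit law always exists, and it is the law of an explicit Brownian last-passage functional. We determine exactly which laws occur and when the limit is Gaussian. We also obtain limit theorems for all vectors and all singular values, convergence of the mean and variance, and a law of the iterated logarithm.

## 1. Introduction

Let $\mathbb K$ be a local field, for instance $\mathbb R$. Let $g_1,g_2,\dots$ be i.i.d. with law $\mu$ on $\mathrm{GL}_d(\mathbb K)$, and put $L_n=g_n\cdots g_1$. Let $N(g)=\max(\|g\|,\|g^{-1}\|)$. We say that $\mu$ has a *finite second moment* if $\log N(g_1)\in L^2$. The Lyapunov exponents are $\lambda_1\ge\dots\ge\lambda_d$.

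### Previous results

After the work of Furstenberg–Kesten [FK], Le Page [LP] and others, the most general results we know on the convergence of $(\log\|L_n\|-n\lambda_1)/\sqrt n$ to a Gaussian law are these.

* Benoist–Quint [BQ, Theorems 1.1 and 4.11] assume a finite second moment and strong irreducibility.
* Péneau [P2] assumes only $\log\|g_1\|\in L^2$ and $\log N(g_1)\in L^1$, but needs strong irreducibility and proximality.
* Barrientos–Malicet [BM], following Aoun–Guivarc'h [AG], drop irreducibility over $\mathbb R$, but need $\lambda_1>\lambda_2$ and an exponential moment.

Non-Gaussian limits are known in examples: see [FK], [BQ, Example 4.15], and [Gr] for the affine group. For irreducible actions, [BQ] states without proof that the limit is a maximum of Gaussian variables. Reductive groups are studied in [BQ2]. To our knowledge, even the existence of a limit law was not known for general $\mu$, or for general finitely supported $\mu$.

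Under stronger hypotheses there are also rates of convergence and local limit theorems [BM, CSXZ, GQX]. We do not address these.

### The limit

Let $\Gamma=\bigcup_{n\ge0}\operatorname{supp}\mu^{*n}$. Its Zariski closure $G$ is a group. Let $G^\circ$ be the Zariski identity component, which has finite index, and let $\Gamma^\circ=\Gamma\cap G^\circ$.

Choose a finite extension $K$ of $\mathbb K$ such that the composition factors of the $G^\circ$-module $V=K^d$ are absolutely irreducible. For $\mathbb K=\mathbb R$, take $K=\mathbb C$. Let $(\rho_i,V_i)_{1\le i\le r}$ be the distinct factors. Changing norms alters log-norms by a bounded amount, so we use Hermitian norms, or maximum norms if $K$ is non-archimedean.

Let $A\subset\operatorname{End}(V)$ be the algebra spanned by $G^\circ$, and let $J=\bigcap_i\ker\rho_i\subset A$. Then $J^d=0$ and $A/J\simeq\prod_i\operatorname{End}(V_i)$. By Wedderburn's principal theorem, $A=S\oplus J$ for a unital subalgebra $S\simeq\prod_i\operatorname{End}(V_i)$. Let $e_i\in S$ be the unit of the $i$-th factor.

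Let $0=\tau_0<\tau_1<\cdots$ be the times at which $L_n\in G^\circ$. Each $V_i$ is strongly irreducible, so the theory of [BQ] applies to it. As we check in §4, there are numbers $\chi_i$ and a covariance matrix $\Sigma$ such that
$$\tau_k^{-1/2}\big(\log\|\rho_i(L_{\tau_k})\|-\chi_i\tau_k\big)_{i\le r}\Longrightarrow\mathcal N(0,\Sigma).$$
Let $B=(B_1,\dots,B_r)$ be a Brownian motion with covariance $\Sigma$.

For a nonzero $d\times d$ matrix $u$, let $V_u$ be the $A$-module generated by the image of $u$. Call a nonempty word $(i_1,\dots,i_k)$ **admissible** if
$$e_{i_k}Ae_{i_{k-1}}A\cdots Ae_{i_1}V_u\ne0 .$$
Deleting letters preserves admissibility. Put $\chi(u)=\max\{\chi_i:e_iV_u\ne0\}$. The letters attaining this maximum are **dominant**, and they form a set $I_u$. Let $\mathcal W_u$ be the set of admissible words of length at most $d$ all of whose letters are dominant.

For a finite set of words $\mathcal W$ and a bounded function $f:[0,1]\to\mathbb R^r$, define
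$$F_{\mathcal W}(f)(t)=\max_{(i_1,\dots,i_k)\in\mathcal W}\ \sup_{0=t_0\le\dots\le t_k=t}\ \sum_{j=1}^k\big(f_{i_j}(t_j)-f_{i_j}(t_{j-1})\big).$$

### New results

In Theorems 1–3, $\mu$ is **any** probability measure with a finite second moment.

**Theorem 1.** *For every $u\neq0$,*
$$\Big(\frac{\log\|L_{\lfloor nt\rfloor}u\|-nt\chi(u)}{\sqrt n}\Big)_{0\le t\le1}\Longrightarrow F_{\mathcal W_u}(B)$$
*in the Skorokhod space. The convergence holds jointly for finitely many $u$, with the same $B$.*

For $u=\mathrm{Id}$ we write $I$ and $\mathcal W$. Then $\chi(\mathrm{Id})=\lambda_1$, and
$$\frac{\log\|L_n\|-n\lambda_1}{\sqrt n}\Longrightarrow X_\infty:=F_{\mathcal W}(B)(1).$$
Taking $u$ of rank one gives the limit law of $\log\|L_nv\|$ for every $v\ne0$. Applying the theorem in $\bigoplus_p\wedge^p\mathbb K^d$ to the projections onto the summands gives the joint limit law of the logarithms of all singular values.

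**Theorem 2.**

(a) *We have $\mathbb E\log\|L_n\|=n\lambda_1+\sqrt n\,\mathbb EX_\infty+o(\sqrt n)$ and $\frac1n\operatorname{Var}\log\|L_n\|\to\operatorname{Var}X_\infty$.*

(b) *The following are equivalent:*

1. *$X_\infty$ is Gaussian, possibly constant;*
2. *$\mathbb EX_\infty=0$;*
3. *$B_i=B_j$ for all $i,j\in I$;*
4. *$\|\rho_i(g)\|/\|\rho_j(g)\|$ is bounded on $\Gamma^\circ$ for all $i,j\in I$.*

*They hold whenever $\lambda_1>\lambda_2$.*

(c) *$X_\infty$ is constant if and only if, for each $i\in I$, the matrices $e^{-n\lambda_1}\rho_i(g)$ with $n\ge0$ and $g\in G^\circ\cap\operatorname{supp}\mu^{*n}$ have norms bounded above and below. (For non-archimedean $K$, read this as a condition on $e^{-n\lambda_1}\|\rho_i(g)\|$.) If $\mathbb K=\mathbb R$, this holds if and only if these matrices lie in a compact group.*

**Theorem 3.** *Let $\sigma_+^2=\max_{i\in I}\Sigma_{ii}$. Let $\sigma_-^2$ be the minimum of $p^{\mathsf T}\Sigma p$ over probability vectors $p$ on $I$. Almost surely, the set of cluster points of*
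$$\frac{\log\|L_n\|-n\lambda_1}{\sqrt{2n\log\log n}}$$
*is $[-\sigma_-,\sigma_+]$.*

**Theorem 4.** *For every covariance matrix $\Sigma$ and every finite nonempty set of words $\mathcal W'$, the law of $F_{\mathcal W'}(B)(1)$ is the limit law for some finitely supported $\mu$ on some $\mathrm{GL}_d(\mathbb R)$.*

Theorem 5, in §7, weakens the moment hypothesis so as to contain Péneau's central limit theorem as well.

**Examples.**

* If $\Gamma$ is irreducible on $\mathbb R^d$, Clifford's theorem gives $J=0$. Hence $X_\infty=\max_{i\in I}B_i(1)$. If $\Gamma$ is strongly irreducible, there is one factor or two complex conjugate factors. Condition 4 then holds, and we recover the Gaussian limit of [BQ].
* Let $g_1=\left(\begin{smallmatrix}a&b\\0&1\end{smallmatrix}\right)$, with $a>0$ and $\log a$ centred of variance 1. Then $X_\infty$ is distributed as $\max(\mathcal N(0,1),0)$ if the maps $x\mapsto ax+b$ have a common fixed point, and as $|\mathcal N(0,1)|$ otherwise. So the composition factors alone do not determine the limit.
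* For $\mathcal W'=\{(1,\dots,d)\}$ and $\Sigma=\mathrm{Id}$, the limit is the law of the largest eigenvalue of a $d\times d$ GUE matrix, by [Ba, GTW].

**Method.** Expanding $L_n$ along $A=S\oplus J$ gives polynomially many terms. The largest of them is described by the last-passage functional. The difficulty is to exclude cancellation between the terms. We do this in §3, by viewing the product as a multilinear function of a few short blocks of increments.

## 2. A lazy walk on $G^\circ$

Let $\epsilon_1,\epsilon_2,\dots$ be independent fair $\{0,1\}$-valued variables, independent of $(g_j)$. Put
$$T_k=\tau_{\epsilon_1+\dots+\epsilon_k},\qquad\theta_k=T_k-T_{k-1},\qquad h_k=L_{T_k}L_{T_{k-1}}^{-1},$$
$$R_k=\sum_{T_{k-1}<j\le T_k}(1+\log^+\|g_j\|).$$
The triples $(h_k,\theta_k,R_k)$ are i.i.d. The law of $h_1$ has the form $\frac12(\delta_{\mathrm{Id}}+\mu')$. Extend the sequence to $k\in\mathbb Z$ by independent copies, and write
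$$q=\mathbb E\theta_1,\qquad H_{s,t}=h_t\cdots h_{s+1},\qquad H_t=H_{0,t}=L_{T_t}.$$

The time $\tau_1$ has an exponential tail, since it is a return time in the finite group $G/G^\circ$. The event $\{\tau_1\ge j\}$ is independent of $g_j$. Hence, for any function $\phi$,
$$\Big\|\sum_{j\le\tau_1}\phi(g_j)\Big\|_2\le\|\phi(g_1)\|_2\sum_j\mathbb P(\tau_1\ge j)^{1/2}.\tag{1}$$
In particular $R_1$ and $\log N(h_1)$ are in $L^2$.

The group $G^\circ$ is open in $G$. So a closed condition that holds almost surely for all $(H_k,T_k)$ holds for all $(g,n)$ with $g\in G^\circ\cap\operatorname{supp}\mu^{*n}$. Moreover, $\Gamma^\circ$ is Zariski dense in $G^\circ$, and $G^\circ$ has no proper Zariski closed subgroup of finite index. This gives:

> **(C)** In a rational representation of $G^\circ$, a finite family of subspaces that is almost surely permuted by $h_1$ consists of $G^\circ$-invariant subspaces.

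In particular, the law of $\rho_i(h_1)$ is strongly irreducible.

The symbol $\mathcal E_n$ denotes a nonnegative nondecreasing random sequence such that $\mathcal E_n/\sqrt n\to0$ almost surely and in $L^2$. It may change from line to line. Examples are $\log(n+2)$, and $\max_{0\le k\le n+m}|\xi_k|$ for fixed $m$ and identically distributed $\xi_k\in L^2$.

## 3. Absence of cancellation

This section uses no moment assumption. Fix a basis $\mathcal B$ of $A$.

**Lemma 6.** *For each $\varepsilon>0$ there are $m\ge1$ and $\eta>0$ such that every linear form $f$ on $A$ satisfies*
$$\mathbb P\big(|f(H_m)|<\eta\max_{a\in\mathcal B}|f(a)|\big)\le\varepsilon .$$
*The same holds for the span of $G^\circ$ in any rational representation.*

For semisimple groups, much stronger estimates on escape from subvarieties are known [Ao, BB]. The induction below follows Furstenberg's minimal-dimension argument. Laziness is needed, as a deterministic walk shows.

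*Proof.* The proof is the same in every representation. Let $\alpha_l(m)$ be the supremum of $\mathbb P(H_m\in W)$ over subspaces $W\subset A$ of dimension at most $l$. We show by induction that $\alpha_l(m)\to0$ for every $l<\dim A$. Clearly $\alpha_0=0$.

Fix $\varepsilon>0$ and choose $m$ with $\alpha_{l-1}(m)<\varepsilon^2$. Let $\Omega$ be the set of $l$-dimensional subspaces of $A$ that contain an invertible matrix. Other $l$-dimensional subspaces are never visited. Put
$$\mathcal F=\{W\in\Omega:\mathbb P(H_m\in W)>\varepsilon\}.$$
If $W_1,\dots,W_p\in\mathcal F$ are distinct, then
$$p^2\varepsilon^2\le\mathbb E\Big(\sum_j\mathbf 1_{H_m\in W_j}\Big)^2\le p+p^2\alpha_{l-1}(m).$$
Hence $\mathcal F$ is finite.

The operator $\Pi\phi(W)=\mathbb E\phi(h_1^{-1}W)$ is a contraction of the real Hilbert space $\ell^2(\Omega)$. We claim that it has no nonzero fixed vector. After a change of sign, such a vector would attain a positive maximum on a finite set, and $h_1$ would almost surely permute that set. By (C), some $W\in\Omega$ would then be a left ideal of $A$. This is impossible, since $W$ is proper and contains an invertible element.

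It follows that $1-\Pi$ has dense range. By laziness, $\Pi=\frac12(1+\Pi')$ for a contraction $\Pi'$. Therefore
$$\|\Pi^k(1-\Pi)\|\le\sum_j\Big|2^{-k}\tbinom kj-2^{-k-1}\tbinom{k+1}j\Big|\longrightarrow0,$$
and $\Pi^k\to0$ strongly. For $W\in\Omega$, conditioning on the last $k$ factors gives
$$\mathbb P(H_{m+k}\in W)\le\varepsilon+\Pi^k\mathbf 1_{\mathcal F}(W)\le\varepsilon+\|\Pi^k\mathbf 1_{\mathcal F}\|_{\ell^2}.$$
This completes the induction.

Now fix $m$ such that $\mathbb P(f(H_m)=0)<\varepsilon$ for all $f\neq0$. Suppose that no $\eta$ works. Then there are forms $f_j$ with $\max_{\mathcal B}|f_j|=1$ and $\mathbb P(|f_j(H_m)|<1/j)>\varepsilon$. A subsequence converges to some $f\ne0$. The reverse Fatou lemma gives $\mathbb P(f(H_m)=0)\ge\varepsilon$, a contradiction. ∎

**Lemma 7.** *Let $(i_1,\dots,i_k)$ be admissible for $u$. There is $c>0$ such that, for all $Q_1,\dots,Q_k\in A$,*
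$$\max_{a_1,\dots,a_k\in\mathcal B}\|Q_ka_k\cdots Q_1a_1u\|\ge c\prod_j\|\rho_{i_j}(Q_j)\|.$$

*Proof.* For $a\in A^k$, define a linear map on the algebra $A^{\otimes k}$ by
$$\Phi_a(Q_1\otimes\dots\otimes Q_k)=Q_ka_k\cdots Q_1a_1u.$$
Let $\mathcal J=\bigcap_{a\in A^k}\ker\Phi_a=\bigcap_{a\in\mathcal B^k}\ker\Phi_a$. We have
$$\Phi_a\big((\otimes b_j)\,x\,(\otimes c_j)\big)=b_k\Phi_{a'}(x),\qquad\text{where } a'_j=c_ja_jb_{j-1},\ b_0=1 .$$
So $\mathcal J$ is a two-sided ideal. By admissibility, it does not contain the idempotent $e=e_{i_1}\otimes\dots\otimes e_{i_k}$.

The homomorphism $\rho=\rho_{i_1}\otimes\dots\otimes\rho_{i_k}$ maps $A^{\otimes k}$ onto a full matrix algebra, which is simple. Suppose that $\rho(\mathcal J)\ne0$. Then $\rho(x)=1$ for some $x\in\mathcal J$. The element $y=e-exe$ lies in the kernel of $A^{\otimes k}\to(A/J)^{\otimes k}$, so it is nilpotent. Since $ey=ye=y$, we get
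$$e=exe\,(e+y+y^2+\cdots)\in\mathcal J,$$
a contradiction.

Thus $\mathcal J\subset\ker\rho$, and $\rho$ factors linearly through $(\Phi_a)_{a\in\mathcal B^k}$. Hence $\|\rho(x)\|\le C\max_{a\in\mathcal B^k}\|\Phi_a(x)\|$ for all $x$. Take $x=Q_1\otimes\dots\otimes Q_k$. ∎

**Corollary 8.** *Let $(i_1,\dots,i_k)$ be admissible and let $\varepsilon>0$. There are $m$ and $c>0$ such that, for all integers $0=t_0<\dots<t_k$ with gaps at least $m$,*
$$\mathbb P\Big(\|H_{t_k}u\|\ge c\prod_j\|\rho_{i_j}(H_{t_{j-1},t_j})\|\Big)\ge1-\varepsilon .$$

*Proof.* Take $m$ and $\eta$ from Lemma 6, applied with $\varepsilon/2k$. Write $H_{t_{j-1},t_j}=Q_jw_j$, where $w_j=H_{t_{j-1},t_{j-1}+m}$. The $w_j$ are independent copies of $H_m$, and they are independent of the $Q_j$.

Condition on the $Q_j$. By Lemma 7, there are a matrix entry $\Psi(a_1,\dots,a_k)$ of $Q_ka_k\cdots Q_1a_1u$ and a point $a\in\mathcal B^k$ with
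$$|\Psi(a)|\ge c'\prod_j\|\rho_{i_j}(Q_j)\|.$$
Here $c'>0$ is deterministic, and $\Psi$ is multilinear.

Replace $a_1,\dots,a_k$ by $w_1,\dots,w_k$, one at a time. By Lemma 6, each replacement multiplies $|\Psi|$ by at least $\eta$, outside an event of conditional probability at most $\varepsilon/2k$. So
$$\|H_{t_k}u\|\ge c'\eta^k\prod_j\|\rho_{i_j}(Q_j)\|$$
with probability at least $1-\varepsilon/2$.

Finally, $\|\rho_{i_j}(Q_j)\|\ge\|\rho_{i_j}(Q_jw_j)\|/\|\rho_{i_j}(w_j)\|$. The denominators are all bounded by a constant with probability at least $1-\varepsilon/2$. ∎

## 4. The composition factors

### Results used from [BQ]

Consider a walk $H_t=h_t\cdots h_1$ that is strongly irreducible on a space $W$ over a local field.

**(F1)** [BQ, Lemma 4.13]. For some $p\ge1$, there is a subquotient $W'$ of $\wedge^pW$ on which the semigroup of the walk is strongly irreducible and proximal. On this semigroup, $\log\|g\|_{W'}=p\log\|g\|_W+O(1)$.

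Now suppose that $W$ itself is also proximal. For lines $x=Kv\subset W$ and $y=Kf\subset W^*$, put
$$\sigma(g,x)=\log\frac{\|gv\|}{\|v\|},\qquad\delta(x,y)=\frac{|f(v)|}{\|f\|\|v\|}.$$

**(F2)** [BQ, Remark 4.4 and Lemma 4.7]. There is a unique stationary probability $\nu$ on $\mathbb P(W)$. Almost surely, $(H_{s-n,s})_*\nu$ converges to a Dirac mass $\delta_{x_s}$ as $n\to\infty$. For each $g$ there is $y_g$ such that $\sigma(g,x)\ge\log\|g\|+\log\delta(x,y_g)$ for all $x$.

The point $x_s$ has law $\nu$ and depends only on $(h_k)_{k\le s}$. It satisfies $x_{s+1}=h_{s+1}x_s$.

The next two facts need a finite second moment.

**(F3)** [BQ, Propositions 4.5 and 4.9]. We have $\sup_y\int|\log\delta(x,y)|\,d\nu(x)<\infty$. There is a continuous function $\psi$ such that $\mathbb E[\sigma(h_1,x)+\psi(h_1x)-\psi(x)]$ does not depend on $x$.

**(F4)** [BQ, Proposition 4.1, Corollary 4.2 and Lemma 4.8]. If $\dim W\ge2$, there are $\gamma>0$ and a summable sequence $(c_t)$ such that, for all unit vectors $v$ and all $x,y$,
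$$\mathbb P\big(\|\wedge^2H_t\|>e^{-2\gamma t}\|H_t\|\|H_tv\|\big)\le c_t,\qquad\mathbb P\big(\delta(H_tx,y)<e^{-\gamma t}\big)\le c_t.$$

Here $\gamma$ is one third of the gap between the first two exponents on $W$. Lemma 4.8 of [BQ] gives the second bound for some rate $c>0$. If $c>\gamma$, apply it to the last $\lfloor\gamma t/c\rfloor$ factors.

### A uniform martingale approximation

Put $\Delta_t(x)=\log\|H_t\|-\sigma(H_t,x)\ge0$ and $D(x)=\sup_{t\ge0}\Delta_t(x)$.

**Lemma 9.** *For a strongly irreducible proximal walk with a finite second moment, $\sup_x\mathbb ED(x)^2<\infty$.*

Péneau [P1] obtains closely related bounds by pivoting. We give a short proof from (F4).

*Proof.* We may assume $\dim W\ge2$. Let $v\in x$ be a unit vector. Write $g=H_t$ and $h=h_{t+1}$, and let $w$ be a unit vector in $gx$.

For a unit vector $z$, we can write $gz=aw+z'$ with $|a|\le\|g\|$ and $\|z'\|=\|gz\wedge w\|\le\|\wedge^2g\|/\|gv\|$. Hence
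$$e^{\Delta_{t+1}-\Delta_t}=\frac{\|hg\|}{\|g\|\|hw\|}\le1+\frac{\|h\|}{\|hw\|}\cdot\frac{\|\wedge^2g\|}{\|g\|\|gv\|}.$$
Condition on $h$. By (F2) and (F4), the right side is at most $1+e^{-\gamma t}$ outside an event of probability at most $2c_t$. The left side is always at most $N(h)^2$. So $\xi_t=(\Delta_{t+1}-\Delta_t)^+$ satisfies
$$\mathbb E\xi_t^p\le e^{-p\gamma t}+2c_t\,\mathbb E(2\log N(h_1))^p\qquad(p=1,2).$$
Summing over $t$ gives $\mathbb ED(x)\le C$ and $\|\xi^*\|_2\le C$, where $\xi^*=\sup_t\xi_t$. The constant $C$ does not depend on $x$.

We finish with the Garsia–Neveu argument. Let $D_n=\max_{t\le n}\Delta_t(x)$, which is in $L^2$. For $a>0$, let $\zeta$ be the first time at which $\Delta_t>a$. For $t\ge\zeta$, submultiplicativity gives
$$\Delta_t\le a+\xi^*+\big[\log\|H_{\zeta,t}\|-\sigma(H_{\zeta,t},H_\zeta x)\big].$$
By the strong Markov property,
$$\mathbb E(D_n-a)^+\le\mathbb E[(\xi^*+C)\mathbf 1_{D_n>a}].$$
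Integrating over $a$ gives $\frac12\mathbb ED_n^2\le\mathbb E[(\xi^*+C)D_n]$. Hence $\|D_n\|_2\le4C$ for all $n$. ∎

We return to the walk of §2. Let $\mathcal G$ be the $\sigma$-field generated by $(h_k,\theta_k)_{k\ge1}$.

**Proposition 10.** *There are numbers $\chi_i$ and an $\mathbb R^r$-valued martingale $M$, with $M_0=0$ and stationary ergodic $L^2$ increments, such that for all $i$ and $0\le s\le t\le n$,*
$$\big|\log\|\rho_i(H_{s,t})\|-\chi_i(T_t-T_s)-(M^i_t-M^i_s)\big|\le\mathcal E_n.\tag{2}$$
*Moreover, for a deterministic constant $C$, almost surely*
$$\big|\log\|\rho_i(H_t)\|-\chi_iT_t-\mathbb E(M_t^i\mid\mathcal G)\big|\le C.\tag{3}$$

*Proof.* Apply (F1) to $V_i$, and use (F2) and (F3) in the resulting space $W'$. Define
$$M^i_k-M^i_{k-1}=\tfrac1p\big[\sigma(h_k,x_{k-1})+\psi(x_k)-\psi(x_{k-1})\big]-\chi_i\theta_k,\tag{4}$$
with $\chi_i$ chosen to make the mean zero. By (F3), these are $L^2$ martingale differences for the filtration generated by $(h_j,\theta_j)_{j\le k}$. They are jointly stationary and ergodic, since they are a factor of an i.i.d. sequence.

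By the cocycle identity, the left side of (2) is at most
$$C+\sup_{t\ge s}\big(\log\|H_{s,t}\|_{W'}-\sigma(H_{s,t},x_s)\big).$$
These variables are identically distributed in $s$. They are in $L^2$ by Lemma 9, because $x_s$ is independent of $(h_k)_{k>s}$. This proves (2).

For (3), note that $\mathbb E(\sigma(H_t,x_0)\mid\mathcal G)=\int\sigma(H_t,x)\,d\nu(x)$. By (F2) and (F3), this equals $\log\|H_t\|_{W'}+O(1)$. ∎

We use three standard properties of martingales with stationary ergodic $L^2$ increments.

* They satisfy Donsker's invariance principle ([Bi, Theorem 23.1] and the Cramér–Wold device).
* They can be coupled with Brownian motion with almost sure error $o(\sqrt{n\log\log n})$ [Cu]. So they satisfy Strassen's functional law of the iterated logarithm.
* The variables $\frac1n\max_{t\le n}|M_t|^2$ are uniformly integrable. To see this, split the increments into bounded martingale differences and martingale differences of small $L^2$ norm, then use the inequalities of Azuma and Doob.

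We have $\tau_k=T_{j(k)}$ with $j(k)/k\to2$ almost surely. So (2) and Donsker's principle give the convergence that defines $\chi_i$ and $\Sigma$ in §1, with $\Sigma=\operatorname{Cov}(M_1)/q$.

## 5. The last-passage formula

Fix $u$ and write $\chi=\chi(u)$. A *path from $s$ to $t$* consists of an admissible word $(i_1,\dots,i_k)$ with $k\le d$ and integers $s=t_0\le\dots\le t_k=t$. Its *$M$-weight* is $\sum_j(M^{i_j}_{t_j}-M^{i_j}_{t_{j-1}})$.

Let $\Lambda_t$ be the largest $M$-weight of a path from $0$ to $t$ whose word is in $\mathcal W_u$. With $|\cdot|$ the maximum norm on $\mathbb R^r$, put
$$Y_t=\log\|H_tu\|-\chi T_t,\qquad U_{s,t}=\log\|H_{s,t}|_{V_u}\|-\chi(T_t-T_s),$$
$$\omega_n(\beta)=\max\{|M_t-M_s|:0\le s\le t\le n,\ t-s\le\beta n\}.$$

**Proposition 11.** *We have $\max_{t\le n}|Y_t-\Lambda_t|/\sqrt n\to0$ in probability.*

*Proof.* **Step 1: expansion.** Write $a=a'+a''$ according to $A=S\oplus J$. The map $a\mapsto a'$ is multiplicative. Also $a'=\sum_ie_ia'$, each $e_i$ commutes with $a'$, and $\|e_ia'\|\le C\|\rho_i(a)\|$.

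Let $0\le s\le t\le n$, and expand $H_{s,t}=(h_t'+h_t'')\cdots(h_{s+1}'+h_{s+1}'')$. Since $J^d=0$, we obtain at most $C(n+1)^d$ terms of the form
$$(e_{i_k}H'_{t_{k-1},t})\,h''_{t_{k-1}}\cdots(e_{i_2}H'_{t_1,t_2-1})\,h''_{t_1}\,(e_{i_1}H'_{s,t_1-1}),$$
where $k\le d$ and $s<t_1<\dots<t_{k-1}\le t$. Such a term vanishes on $V_u$ unless its word is admissible.

Bound the factors in parentheses using (2), and use $\|h_j''\|\le Ce^{R_j}$. Single increments of $M$ and $T$ can be absorbed in $\mathcal E_n$. With $Z^i_t=M^i_t-(\chi-\chi_i)T_t$, we obtain
$$U_{s,t}\le\max\{Z\text{-weight of a path from }s\text{ to }t\}+\mathcal E_n.\tag{5}$$
Every letter of an admissible word has $\chi_i\le\chi$. So the $Z$-weight of a path is at most its $M$-weight, and
$$U_{s,t}\le d\max_{s\le a\le b\le t}|M_b-M_a|+\mathcal E_n.\tag{6}$$

**Step 2: upper bound.** Fix $\beta>0$. Almost surely, $\max_{t\le n}(|M_t|+|T_t-qt|)=o(n)$. In particular $\Lambda_t\ge-o(n)$ uniformly in $t\le n$.

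Consider a path from $0$ to $t\le n$. If it has a non-dominant segment longer than $\beta n$, its $Z$-weight is at most $-cn+o(n)$, where $c=c(\beta)>0$. This is less than $\Lambda_t$ for large $n$.

Otherwise, absorb each run of non-dominant segments into a neighbouring dominant segment. If the word has no dominant letter, replace it by one letter of $I_u$. The new word lies in $\mathcal W_u$, and the $M$-weight changes by at most $2d\,\omega_n(\beta)$.

Since $Y_t\le U_{0,t}+\log\|u\|$, inequality (5) gives, almost surely for all large $n$,
$$\max_{t\le n}(Y_t-\Lambda_t)\le2d\,\omega_n(\beta)+\mathcal E_n.\tag{7}$$

**Step 3: lower bound.** Fix an integer $p\geq1$ and $\varepsilon>0$. Consider the paths from $0$ whose word is in $\mathcal W_u$ and whose times are strictly increasing points of the grid $\{\lfloor ln/p\rfloor:0\le l\le p\}$. Their number is bounded independently of $n$. By Corollary 8 and (2), for large $n$ and with probability at least $1-\varepsilon$, each of them satisfies
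$$Y_{t_k}\ge(\text{its }M\text{-weight})-\mathcal E_n.$$
Here $\mathcal E_n$ depends on $p$ and $\varepsilon$.

Work on this event, and let $1\le t\le n$. Take a path attaining $\Lambda_t$, round its times up to the grid, and delete the empty segments. The new path ends at some $t'\in[t,t+2n/p]$, and so
$$Y_{t'}\ge\Lambda_t-2d\,\omega_n(2/p)-\mathcal E_n.$$
The image of $H_tu$ lies in $V_u$, so $Y_{t'}\le Y_t+U_{t,t'}$. By (6),
$$\max_{t\le n}(\Lambda_t-Y_t)\le3d\,\omega_n(2/p)+\mathcal E_n.\tag{8}$$

Donsker's principle gives $\lim_{\beta\to0}\limsup_n\mathbb P(\omega_n(\beta)>\varepsilon\sqrt n)=0$. The proposition now follows from (7) and (8). ∎

## 6. Proofs of Theorems 1–4

Put $X_n=\log\|L_nu\|-n\chi$, so that $X_{T_k}=Y_k$. Define $k=k(n)$ by $T_k\le n<T_{k+1}$. Then $k(n)/n\to1/q$ almost surely. Submultiplicativity gives
$$Y_{k+1}-CR_{k+1}\le X_n\le Y_k+CR_{k+1}.\tag{9}$$

### Proof of Theorem 1

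The processes $b_n(t)=M_{\lfloor nt/q\rfloor}/\sqrt n$ converge in law to $B$, and
$$\Lambda_{\lfloor nt/q\rfloor}/\sqrt n=F_{\mathcal W_u}(b_n)(t).$$
The map $F_{\mathcal W_u}$ is $2d$-Lipschitz for the uniform norm, and it preserves continuity. By Proposition 11, the processes $Y_{\lfloor nt/q\rfloor}/\sqrt n$ converge to $F_{\mathcal W_u}(B)$. This holds on any compact time interval, and jointly in $u$.

The limit is continuous, and $\sup_{t\le1}|k(\lfloor nt\rfloor)/n-t/q|\to0$ almost surely. So replacing the index $\lfloor nt/q\rfloor$ by $k(\lfloor nt\rfloor)$ or $k(\lfloor nt\rfloor)+1$ changes the process by a uniform $o(1)$ in probability. Now apply (9). ∎

From now on $u=\mathrm{Id}$. Since $\|\rho_i(g)\|\le C\|g\|$, (2) and (9) give
$$X_n\ge\max_{i\in I}M^i_{k(n)}-\mathcal E_{k(n)},\qquad Y_k\ge\max_{i\in I}M^i_k-\mathcal E_k.\tag{10}$$

### Proof of Theorem 2

(a) The event $\{\epsilon_1+\dots+\epsilon_{4n}>n\}$ is independent of $X_n$ and has probability at least $1/2$. On it $k(n)<4n$, so (6), (9) and (10) give
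$$|X_n|\le2d\max_{t\le4n}|M_t|+\mathcal E_{4n}.$$
Hence $X_n^2/n$ is uniformly integrable, and the first two moments of $X_n/\sqrt n$ converge.

(b) Under condition 3 the sums defining $F_{\mathcal W}(B)$ telescope. This gives conditions 1 and 2.

In general, $X_\infty\ge B_i(1)$ for each $i\in I$. Condition 2 forces equality for every $i$, which gives condition 3.

Assume condition 1. If one Gaussian variable dominates another, their variances are equal, as one sees by comparing quantiles at both ends. So $B_i(1)$, $B_j(1)$ and $\frac12(B_i(1)+B_j(1))$ all have the variance of $X_\infty$. The parallelogram identity gives condition 3.

Condition 3 means that $M^i=M^j$ for $i,j\in I$. By (3), $\log\|\rho_i(H_t)\|-\log\|\rho_j(H_t)\|$ is then bounded by a deterministic constant. By §2 this gives condition 4. Conversely, condition 4 implies condition 3 by the definition of $\Sigma$.

If $I$ contains two distinct letters $i,j$, then $V_i\otimes V_j$ is a subquotient of $\wedge^2V$. Hence $\lambda_1+\lambda_2\ge2\lambda_1$. So $\lambda_1>\lambda_2$ forces $|I|=1$.

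(c) By (b), $X_\infty$ is constant exactly when $M^i=0$ for all $i\in I$. By (3) and the definition of $\Sigma$, this is equivalent to the stated bounds.

Assume these bounds and $\mathbb K=\mathbb R$. Let $V'\subset V_i$ be a minimal nonzero $G^\circ$-invariant real subspace. It spans $V_i$ over $\mathbb C$, and it is strongly irreducible by (C). The walk with steps $e^{-\lambda_1\theta_k}\rho_i(h_k)|_{V'}$ has bounded log-norm. By [BQ, Theorem 1.1], an unbounded image in $\mathrm{PGL}(V')$ would give a nondegenerate Gaussian limit. So that image is bounded.

The semigroup of the matrices $e^{-n\lambda_1}\rho_i(g)$ is therefore relatively compact in $\mathrm{GL}(V')$, and hence in $\mathrm{GL}(V_i)$. Its closure is a compact group. The converse is clear. ∎

### Proof of Theorem 3

Choose vectors $v_i\in\mathbb R^r$ with $\langle v_i,v_j\rangle=\Sigma_{ij}$. Let $v$ be the point of least Euclidean norm in the convex hull of $(v_i)_{i\in I}$. Then
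$$\sigma_+=\max_{i\in I}\|v_i\|,\qquad\sigma_-=\|v\|,\qquad\langle v_i,v\rangle\ge\|v\|^2\quad(i\in I).$$

Put $a_k=\sqrt{2qk\log\log k}$ and $f_k(t)=M_{\lfloor kt\rfloor}/a_k$. By Strassen's law, $(f_k)$ is almost surely relatively compact for the uniform norm. Its cluster points are exactly the functions
$$f=(\langle v_i,\phi\rangle)_i,\qquad\phi(0)=0,\quad\int_0^1\|\phi'\|^2\le1.$$
In particular, $\lim_{\beta\to0}\limsup_k\omega_k(\beta)/a_k=0$. So (7) and (10) give, almost surely,
$$\max_{i\in I}f_k^i(1)-o(1)\le Y_k/a_k\le F_{\mathcal W}(f_k)(1)+o(1).$$
By (9) and (10), the same bounds hold for $X_n/a_k$ with $k=k(n)$.

For each cluster point $f$ we have
$$F_{\mathcal W}(f)(1)\le\sigma_+\int_0^1\|\phi'\|\le\sigma_+,\qquad\max_{i\in I}f^i(1)\ge\langle v,\phi(1)\rangle\ge-\sigma_-.$$
Since $a_{k(n)}\sim\sqrt{2n\log\log n}$, all cluster points in the theorem lie in $[-\sigma_-,\sigma_+]$.

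Now take $\phi(t)=tz$ with $\|z\|\le1$. Both bounds then equal $\max_{i\in I}\langle v_i,z\rangle$. This number is therefore a cluster point of $Y_k/a_k=X_{T_k}/a_k$. It depends continuously on $z$, and it attains $\sigma_+$. It equals $-\sigma_-$ at $z=-v/\|v\|$, or at $z=0$ if $v=0$. So it takes every value in $[-\sigma_-,\sigma_+]$. ∎

### Proof of Theorem 4

Choose a finitely supported centred random vector $\xi$ with covariance $\Sigma$. Discard unused letters, and identify letters $i,j$ for which $\xi_i=\xi_j$ almost surely. This does not change $F_{\mathcal W'}(B)$.

For each word $(i_1,\dots,i_k)\in\mathcal W'$, form a lower triangular block with diagonal $(e^{\xi_{i_1}},\dots,e^{\xi_{i_k}})$. Below the diagonal, put independent fair $\{0,1\}$-valued entries, independent of $\xi$. Let $g_1$ be the direct sum of these blocks.

Every $g\in\Gamma$ has positive eigenvalues. So a polynomial function of $g^n$ is an exponential polynomial in $n$ with real exponents. If it vanishes for all positive multiples of some integer, it vanishes at $n=1$. Since some power of $g$ lies in $G^\circ$, so does $g$. Thus $G=G^\circ$.

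The algebra $A$ is spanned by the strictly lower triangular matrices in each block, together with the projections $e_i$ onto the coordinates labelled $i$. All $\chi_i$ vanish, and the covariance is $\Sigma$. The admissible words are those obtained from words of $\mathcal W'$ by deleting letters and repeating letters consecutively. Hence $F_{\mathcal W}=F_{\mathcal W'}$. ∎

## 7. Weaker moments

**Theorem 5.** *Assume only that*
$$\log^+\|g_1\|\in L^2,\qquad\log N(g_1)\in L^1,\qquad\log\|\rho_i(L_{\tau_1})\|\in L^2\quad\text{for }i\in I.$$
*Here $\chi_i=\lim_k\tau_k^{-1}\log\|\rho_i(L_{\tau_k})\|$, and $\Sigma$ and $B$ are indexed by $I$. Then Theorem 1 for $u=\mathrm{Id}$, Theorem 2(a) and Theorem 3 remain true.*

The proof uses one further result, which was not needed above.

**(F5)** [P2, Theorem 1.3]. Consider a strongly irreducible proximal walk over a local field, with $\log N(h_1)\in L^1$. Then
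$$\log\|H_{0,t}\|+\log\|H_{-s,0}\|-\log\|H_{-s,t}\|$$
is bounded in $L^2$, uniformly in $s,t\ge1$.

*Proof of Theorem 5.* By (1) we still have $R_1\in L^2$. Wald's identity gives $\log N(h_1)\in L^1$. Besides $R_1\in L^2$ and §3, the proofs of the listed statements use only two things:

* inequality (2) for dominant letters;
* for non-dominant letters, the upper bound on $\log\|\rho_i(H_{s,t})\|$ in (2), where $\chi_i$ may be replaced by any $\chi_i'<\lambda_1$.

We establish both.

*Non-dominant letters.* Choose $m$, and then $C$, so large that
$$f_k=\tfrac1m\max\big(\log\|\rho_i(H_{k,k+m})\|,-C\big)$$
has mean $q\chi_i'$ with $\chi_i'<\lambda_1$. Each $f_k$ is in $L^2$. Averaging over the $m$ ways of cutting $[s,t]$ into blocks of length $m$ and two shorter end pieces gives
$$\log\|\rho_i(H_{s,t})\|\le\sum_{s\le k<t}f_k+\mathcal E_n.$$
The variable $f_k-\chi_i'\theta_{k+1}$ is a centred $L^2$ function of $m$ consecutive i.i.d. variables. By Gordin's decomposition, it is a stationary martingale difference plus an $L^2$ coboundary. This gives the required bound.

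*Dominant letters.* Work in the proximal space $W'$ of (F1). The case $\dim W'=1$ is immediate. As $s\to\infty$, all limit points of the normalized matrices $H_{-s,0}$ have rank one and image $x_0$ [BQ2, Chapter 4]. So (F5) and Fatou's lemma give
$$\sup_t\mathbb E\Delta_t(x_0)^2<\infty.$$

Next, there is $C_0$ such that $\mathbb P(\Delta_t(x)\le C_0)\ge1/2$ for all $t$ and $x$. Indeed, irreducibility and compactness give $\max_a\|Qav\|\ge c\|Q\|\|v\|$, where $a$ runs over a basis of the span of $G^\circ$ in $\operatorname{End}(W')$. For $t\ge m$, apply Lemma 6 to $H_t=H_{m,t}H_m$, as in Corollary 8. For $t<m$, use $\Delta_t(x)\le2\log N(H_t)$.

Let $\zeta$ be the first time at which $\Delta_t(x_0)>a$. On $\{\zeta\le n\}$, we have $\|H_n\|\ge e^{-C_0}\|H_{\zeta,n}\|\|H_\zeta\|$ with conditional probability at least $1/2$. In that case $\Delta_n(x_0)>a-C_0$. Therefore
$$\mathbb P\big(\max_{t\le n}\Delta_t(x_0)>a\big)\le2\,\mathbb P(\Delta_n(x_0)>a-C_0),$$
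and $D(x_0)\in L^2$. By the third hypothesis, $\sigma(h_1,x_0)=\log\|h_1\|_{W'}-\Delta_1(x_0)$ is also in $L^2$.

Let $\Pi$ be the Markov operator on $L^2(\nu)$, and put $\phi(x)=\mathbb E\sigma(h_1,x)-\mathbb E\sigma(h_1,x_0)$. The sums
$$\sum_{k<t}\Pi^k\phi(x)=\mathbb E\Delta_t(x_0)-\mathbb E\Delta_t(x)$$
are bounded in $L^2(\nu)$. A weak limit point $\psi$ of their Cesàro averages solves $\phi=\psi-\Pi\psi$. Define $M^i$ by (4) with this $\psi$. The proof of (2) then applies, with $\max_{s\le n}|\psi(x_s)|$ included in $\mathcal E_n$. ∎

**Comparison with [P2].** Under Péneau's hypotheses, $V$ is the only factor. Put $\ell_j=\log(\|g_j\|\|g_j^{-1}\|)\in L^1$. Peeling off all factors except the one with the largest $\ell_j$ gives
$$0\le\sum_{j\le\tau_1}\log\|g_j\|-\log\|L_{\tau_1}\|\le\sum_{i<j\le\tau_1}\min(\ell_i,\ell_j).$$
For $i<j$ we have $\mathbb E\min(\ell_i,\ell_j)^2\le(\mathbb E\ell_1)^2$ and $\mathbb P(\tau_1\ge j\mid g_i,g_j)\le Ce^{-cj}$. Together with (1), this gives $\log\|L_{\tau_1}\|\in L^2$. So his hypotheses imply ours.

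**The third hypothesis cannot be dropped.** Take $g_1=\operatorname{diag}(e^\xi,e^{-1})$, where $\xi$ is centred, bounded above and of infinite variance. The first two hypotheses hold and $\lambda_1=0$, but $\log\|L_n\|/\sqrt n$ is not tight.
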